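\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bmm}{\boldsymbol m}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sT}{{\mathsf T}}
\newcommand{\bAT}{\beta_{\rm AT}}

\title{Topological trivialization of the TAP equations\\ up to the de Almeida--Thouless line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a GOE matrix, an inverse temperature $\beta$ and an external field $h>0$, we count the solutions of the Thouless--Anderson--Palmer (TAP) equations of the Sherrington--Kirkpatrick model. Physicists have long predicted that there is a single physical solution on the high-temperature side of the de Almeida--Thouless (AT) line, and that solutions proliferate once this line is crossed.

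We prove that, in the whole open AT region and with probability $1-e^{-cn}$, exactly one solution satisfies Plefka's condition. It is a nondegenerate local maximum of the TAP free energy. At every point strictly beyond the AT line, the expected number of such solutions grows exponentially.

The proof follows an idea of Montanari and Saeed for empirical risk minimization. We bound the Kac--Rice determinant by a variational formula in one scalar, and choose the scalar so that the rate function becomes a relative entropy. A new one-dimensional inequality covers the points where this choice is not allowed.
\end{abstract}

\section{Introduction}

Given an $n\times n$ GOE matrix $W$, the TAP free energy \cite{TAP77} of the Sherrington--Kirkpatrick (SK) model is the function of $\bmm\in(-1,1)^n$
\[
\cF_n(\bmm)=\frac{\beta}{2n}\langle\bmm,W\bmm\rangle+\frac1n\sum_{i=1}^n\big\{hm_i+\mathrm{Ent}(m_i)\big\}+\frac{\beta^2}{4}\Big(1-\frac{\|\bmm\|^2}{n}\Big)^2 .
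\]
Here $\mathrm{Ent}(m)$ is the entropy of a $\pm1$ spin with mean $m$. The critical points of $\cF_n$ are the solutions of the TAP equations
\begin{equation}\label{eq:TAP}
\bmm=\tanh\big(h\mathbf 1+\beta W\bmm-\beta^2(1-\|\bmm\|^2/n)\,\bmm\big).
\end{equation}
A solution is regarded as physical only if it satisfies Plefka's condition \cite{Ple82}
\begin{equation}\label{eq:Plefka}
\frac{\beta^2}{n}\sum_{i=1}^n(1-m_i^2)^2\le1 .
\end{equation}
We then call it a \emph{Plefka solution}. Let $g\sim\mathsf N(0,1)$, and let $q_\star$ solve $q=\E\tanh^2(h+\beta\sqrt q\,g)$. The AT region \cite{dAT78} is defined by
\begin{equation}\label{eq:AT}
\beta^2\,\E\cosh^{-4}(h+\beta\sqrt{q_\star}\,g)<1 .
\end{equation}
It has the form $\beta<\bAT(h)$; see Lemma~\ref{lem:gauss}. According to a picture that goes back to Bray and Moore \cite{BM80} (see also \cite{MLC06}), there is one physical solution in this region, and exponentially many beyond it.

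Uniqueness is elementary when $\beta$ is so small that $\cF_n$ is concave, but concavity fails in part of the AT region \cite{GSS23}. Bolthausen \cite{Bol14} constructed an approximate solution throughout the region. His construction gives no information on other solutions. Lopatto \cite{Lop26} recently proved that the free energy of the model is replica symmetric up to the AT line. This does not exclude other solutions either, since they may have negligible Gibbs weight. Sharp trivialization thresholds are known for spherical models \cite{BCNS22}. To our knowledge, the question has remained open for the SK model.

This paper contains three results.
\begin{enumerate}
\item[{\sf R1.}] A variational upper bound on the expected number of TAP solutions with a given empirical distribution (Theorem~\ref{thm:var}).
\item[{\sf R2.}] The resulting rate function is nonnegative for $\beta<\bAT$, with a single zero compatible with Plefka's condition. It takes negative values for $\beta>\bAT$ (Theorem~\ref{thm:rate}).
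\item[{\sf R3.}] For $\beta<\bAT$ there is, with high probability, exactly one Plefka solution (Theorem~\ref{thm:unique}). For $\beta>\bAT$ the expected number of Plefka solutions is exponentially large (Theorem~\ref{thm:many}).
\end{enumerate}

The Kac--Rice formula was applied rigorously to TAP equations by Fan, Mei and Montanari \cite{FMM21}. They proved the Bray--Moore formula as an upper bound, and used it to study $\mathbb Z_2$ synchronization at large signal-to-noise ratio. Celentano, Fan and Mei \cite{CFM23} proved local convexity in that problem by applying the Sudakov--Fernique inequality to the conditioned Hessian, and we borrow this step. The determinant in the Bray--Moore formula is analyzed in \cite{BCG24}. The recent papers \cite{Bou26,Pei26} study critical points of the generalized TAP functional according to their free energy.

\paragraph{Localizing TAP solutions via Kac--Rice.}
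Our starting point is the work of Montanari and Saeed \cite{MS26} on non-convex empirical risks, which builds on \cite{AMS25}. They write the log-determinant of the Hessian as a minimum over a scalar, whose optimal value is a Stieltjes transform. They then substitute a different value, which depends on the point being counted. This turns the rate function into a relative entropy with respect to the image of a Gaussian under a proximal map. The substitution is allowed only in a stability range, and their theorem therefore asks for a large sample ratio.

For the TAP equations, the value to be substituted is determined by a scalar statistic $t$ of the solution. The substitution is allowed when $t\le0$, and the same identity handles all $\beta\le1$. Our main new ingredient is Proposition~\ref{prop:main}, which excludes $t>0$ in the rest of the AT region. A continuation argument in $\beta$ then leads from trivialization of the rate function to exact uniqueness.

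\section{Main results}

\subsection{Assumptions}

\begin{assumption}[Disorder]
$W$ is symmetric, and the entries $W_{ij}\sim\mathsf N(0,(1+\delta_{ij})/n)$, $i\le j$, are independent.
\end{assumption}

\begin{assumption}[Regime]
The field $h>0$ is fixed, $\beta$ lies in a fixed interval $[\beta_0,\beta_1]\subset(0,\infty)$, and $n\to\infty$.
\end{assumption}

\subsection{Definitions}

\paragraph{Functionals of a solution.}
We use the coordinates $x_i=\operatorname{artanh}m_i$, and write
\[
m=m(x)=\tanh x,\qquad p=m'=1-m^2,\qquad B=\beta^{-2},\qquad \gamma_v=\mathsf N(h,v).
\]
The density of $\gamma_v$ is denoted by $\gamma_v(x)$. For a probability measure $\nu$ on $\R$ with finite second moment, write $\nu[f]=\int f\,d\nu$ and set
\begin{equation}\label{eq:stats}
q=\nu[m^2],\qquad v=\beta^2q,\qquad b=\beta^2(1-q),\qquad t=\frac12\Big(\frac{\nu[(x-h)m]}{q}-b\Big).
\end{equation}
For $\bx\in\R^n$, these quantities refer to the empirical distribution $\hat\nu=n^{-1}\sum_i\delta_{x_i}$. Plefka's condition reads $\nu[p^2]\le B$. We put $v_\star=\beta^2q_\star$ and $\nu_\star=\gamma_{v_\star}$. Gaussian integration by parts shows that $t=0$ at $\nu_\star$.

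\paragraph{Sets of solutions.}
Measures carry the weak topology, with the bounded-Lipschitz metric $d_{\rm BL}$. For $\varepsilon\in[0,1]$, define
\[
\cG_\varepsilon=\big\{(\beta,\nu):\ \beta\in[\beta_0,\beta_1],\ \ \nu[(x-h+bm)^2]\le(2+\varepsilon)^2v\big\}.
\]
At a solution of \eqref{eq:TAP}, this condition says that $\|W\bmm\|\le(2+\varepsilon)\|\bmm\|$. For $\varepsilon>0$ it therefore holds at all solutions, outside an event of exponentially small probability.

On $\cG_1$ we have $\nu[(x-h)^2]^{1/2}\le(3\beta+\beta^2)\sqrt q$, and hence $\tanh h\le(1+3\beta+\beta^2)\sqrt q$. So second moments are bounded and $q$ is bounded below. Consequently $\cG_\varepsilon$ is compact, and the functionals \eqref{eq:stats} are continuous on it. By Cauchy--Schwarz,
\begin{equation}\label{eq:spectral}
t+b=\frac{\nu[(x-h+bm)m]}{2q}\le\beta\qquad\text{on }\cG_0 .
\end{equation}
For $\cB\subseteq\cG_1$, let $\cZ_n(\beta;\cB)$ be the set of solutions of \eqref{eq:TAP} with $(\beta,\hat\nu)\in\cB$.

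\subsection{The variational formula}

Define
\begin{equation}\label{eq:Phi}
\Psi(\nu,s)=\nu[sp-\log(1+sp)]-\frac{Bs^2}{2},\qquad
\Phi(\beta,\nu)=\KL(\nu\|\gamma_v)-Bt^2+\sup_{s\ge0}\Psi(\nu,s).
\end{equation}
The supremum is attained in $[0,2\beta^2]$, so it is continuous in $(\beta,\nu)$. Thus $\Phi$ is lower semicontinuous on $\cG_1$.

\begin{theorem}\label{thm:var}
For every closed set $\cB\subseteq\cG_1$,
\[
\limsup_{n\to\infty}\frac1n\log\sup_{\beta\in[\beta_0,\beta_1]}\E|\cZ_n(\beta;\cB)|\le-\inf_{\cB}\Phi .
\]
\end{theorem}

\begin{remark}
The choice $s=0$ gives the Bray--Moore bound, as in \cite{FMM21}. It is optimal under Plefka's condition, because $\Psi(\nu,s)\le s^2(\nu[p^2]-B)/2$ for $s\ge0$. Even then, as in \cite{MS26}, a suboptimal choice is what reveals the sign of $\Phi$.
\end{remark}

\subsection{Rate trivialization}

\begin{theorem}\label{thm:rate}
\begin{enumerate}
\item If $\beta<\bAT(h)$ and $(\beta,\nu)\in\cG_0$, then $\Phi(\beta,\nu)\ge0$. If moreover $\nu[p^2]\le B$, then equality holds if and only if $\nu=\nu_\star$.
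\item If $\beta>\bAT(h)$, there is a measure $\nu$ with $\nu[p^2]<B$, $\nu[(x-h+bm)^2]<4v$ and $\Phi(\beta,\nu)<0$.
\end{enumerate}
\end{theorem}

\section{The number of TAP solutions}

\begin{theorem}[Uniqueness in the AT region]\label{thm:unique}
Let $h>0$, $\beta<\bAT(h)$ and $\eta>0$. There is $c>0$ such that, for large $n$ and with probability at least $1-e^{-cn}$, the TAP equations have exactly one Plefka solution $\bmm_\star$. On the same event, this solution satisfies
\[
d_{\rm BL}(\hat\nu,\nu_\star)\le\eta,\qquad -n\nabla^2\cF_n(\bmm_\star)\succeq cI .
\]
Moreover, counting all solutions whether or not they satisfy \eqref{eq:Plefka},
\begin{equation}\label{eq:zero}
\lim_{\varepsilon\downarrow0}\limsup_{n\to\infty}\frac1n\log\E|\cZ_n(\beta;\cG_\varepsilon)|=0 .
\end{equation}
\end{theorem}

At any solution, $\cF_n=\hat\nu[\log2\cosh x]-qt+\beta^2(1-q)^2/4$. Hence $\cF_n(\bmm_\star)$ converges in probability to the replica symmetric free energy. For $\beta\le1$, condition \eqref{eq:Plefka} is automatic, so $\bmm_\star$ is the only critical point of $\cF_n$.

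\begin{theorem}[Proliferation beyond the AT line]\label{thm:many}
Let $h>0$, $\beta>\bAT(h)$ and $\cB=\{(\beta,\nu)\in\cG_0:\nu[p^2]\le B\}$. Then
\[
\liminf_{n\to\infty}\frac1n\log\E|\cZ_n(\beta;\cB)|>0 .
\]
\end{theorem}

\begin{remark}
Plefka's condition cannot be dropped from the uniqueness statement. Take $h=\beta^{3/2}$ with $\beta$ large, so that \eqref{eq:AT} holds. If $\|W\|\le3$, then $\langle\bmm,\nabla\cF_n\rangle\le3\beta/2+h-\beta^2/4<0$ on the sphere $q=1/2$. The maximum of $\cF_n$ over $\{q\le1/2\}$ is therefore attained at a critical point. There $\beta^2\hat\nu[p^2]\ge\beta^2/4>1$.
\end{remark}

\begin{remark}
Theorem~\ref{thm:many} concerns the expected number of solutions, and we make no claim about the typical number beyond the AT line. We also do not treat $\beta=\bAT$, nor compare $\bmm_\star$ with the Gibbs magnetization.
\end{remark}

\section{Proofs}

Below, $c$ and $C$ are positive constants that do not depend on $n$. Two auxiliary lemmas are proved in the appendix.

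\subsection{Proof of the variational upper bound: Theorem~\ref{thm:var}}

The TAP equations read $T(\bx)=0$, where $T(\bx)=\bx-h\mathbf1+b\bmm-\beta W\bmm$. With $D=\mathrm{diag}(p(x_i))$, the Jacobian of $T$ is $J=HD$, where
\[
H=-n\nabla^2\cF_n=D^{-1}+bI-\beta W-\tfrac{2\beta^2}{n}\bmm\bmm^\sT .
\]
On $\R^n\setminus\{0\}$, $T$ is a smooth Gaussian field that is nondegenerate at each point. Let $\pi(\bx)$ be the density of $T(\bx)$ at zero. The Kac--Rice formula \cite[Theorems 6.2 and 6.4]{AW09} gives, for any open set of matrices $\mathcal O$,
\begin{equation}\label{eq:KR}
\E\,\#\{\bx\in\cZ_n(\beta;\cB):H\in\mathcal O\}
=\int_{(\beta,\hat\nu)\in\cB}\pi(\bx)\,\E\big[|\det J|\,\mathbf 1_{H\in\mathcal O}\,\big|\,T(\bx)=0\big]\,d\bx .
\end{equation}

Put $e=\bmm/\|\bmm\|$ and $\Pi=I-ee^\sT$. Since $\beta W\bmm\sim\mathsf N(0,v(I+ee^\sT))$, the definition of $t$ yields
\begin{equation}\label{eq:density}
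\pi(\bx)=2^{-1/2}\,e^{nB(t^2-b^2/2)}\prod_{i=1}^n\gamma_v(x_i).
\end{equation}
Conditioning on $T(\bx)=0$ fixes $W\bmm$ and leaves the law of $\Pi W\Pi$ unchanged. So the conditional law of $H$ is that of
\begin{equation}\label{eq:condH}
H=H_0-\beta\Pi W\Pi,\qquad H_0=D^{-1}+b\Pi-L,\qquad L=\frac{\bmm\bl^\sT+\bl\bmm^\sT}{nq}.
\end{equation}
Here $\bl$ has entries $\ell(x_i)$, with $\ell(x)=x-h+(v-t-b/2)m$. On $\cG_1$ we have $\|L\|\le C$.

Part (b) of the next lemma is a finite-$n$ counterpart of the variational formula for the logarithmic potential in \cite{MS26}.

\begin{lemma}\label{lem:det}
Let $W'$ be an $N\times N$ principal submatrix of $W$. Let $A$ be a deterministic symmetric matrix with eigenvalues $a_1,\dots,a_N$.
\begin{enumerate}
\item[(a)] $\E\det(A-\beta W')=\E\det(A+i\xi I)$, where $\xi\sim\mathsf N(0,\beta^2/n)$.
\item[(b)] If $\chi<\min_ja_j$ and $n^{-1}\sum_j(a_j-\chi)^{-2}\le B$, then
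\[
\E[\det(A-\beta W')^2]^{1/2}\le Cn^{3/2}e^{nB\chi^2/2}\det(A-\chi I).
\]
\end{enumerate}
\end{lemma}

Let $s$ maximize $\Psi(\hat\nu,\cdot)$ over $[0,\infty)$. Then $\partial_s^2\Psi\le0$ at $s$. This holds also when $s=0$, because $\partial_s\Psi(\hat\nu,0)=0$. Thus $\hat\nu[p^2/(1+sp)^2]\le B$, which is the hypothesis of Lemma~\ref{lem:det}(b) for $A=D^{-1}+bI$ and $\chi=b-s$.

Let $A_\perp$ and $H_\perp$ be the compressions of $A$ and $H$ to $e^\perp$. Then $H_\perp$ has the law of $A_\perp-\beta W'$, with $N=n-1$. With $w=\Pi H_0e$, expansion along the direction $e$ gives
\begin{equation}\label{eq:border}
\det H=(1+e^\sT H_0e)\det H_\perp-\det(H_\perp+ww^\sT).
\end{equation}
By interlacing, both $A_\perp$ and $A_\perp+ww^\sT$ inherit the hypothesis of Lemma~\ref{lem:det}(b). Since $A-\chi I\succeq I$, we also have
\[
\det(A_\perp-\chi I)\le\det(A_\perp+ww^\sT-\chi I)\le(1+\|w\|^2)\det(A-\chi I).
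\]
On $\cG_1$ we have $|x_i|\le C\sqrt n$, so $\|H_0\|\le e^{C\sqrt n}$. Combining these bounds with \eqref{eq:density} and $Bb=\hat\nu[p]$, we obtain
\begin{equation}\label{eq:pointwise}
\pi(\bx)\,\E\big[(\det J)^2\,\big|\,T(\bx)=0\big]^{1/2}
\le\exp\Big\{C\sqrt n+nBt^2-n\sup_{s\ge0}\Psi(\hat\nu,s)\Big\}\prod_{i=1}^n\gamma_v(x_i).
\end{equation}

Fix $\delta>0$ and $(\beta',\nu')\in\cB$. Second moments are bounded on $\cG_1$. Hence, in a small neighborhood of $(\beta',\nu')$, freezing $B$, $t$, $v$ and $\sup\Psi$ changes the right side of \eqref{eq:pointwise} by a factor at most $e^{n\delta}$. By Sanov's theorem and lower semicontinuity of $\KL$, its integral over a small enough neighborhood is at most $\exp\{-n\min(\Phi(\beta',\nu'),1/\delta)+3n\delta\}$ for large $n$. Finitely many such neighborhoods cover $\cB$. Letting $\delta\to0$ proves the theorem. \qed

\subsection{Proof of rate trivialization: Theorem~\ref{thm:rate}}

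Let $\tau\in\R$, and suppose that $x\mapsto x-\tau m$ is injective with positive derivative on a set of full $\nu$-measure. Let $\nu^\tau$ be the image of $\nu$ under this map. A change of variables gives
\[
\KL(\nu^\tau\|\gamma_v)=\KL(\nu\|\gamma_v)-\nu[\log(1-\tau p)]-\tau B(b+2t)+B\tau^2/2 .
\]
Equivalently,
\begin{equation}\label{eq:prox}
\KL(\nu\|\gamma_v)-Bt^2=\KL(\nu^\tau\|\gamma_v)-B(t-\tau)^2-\Psi(\nu,-\tau).
\end{equation}
For $\tau<0$, the inverse of the map is the proximal operator of $|\tau|\log\cosh$.

\begin{proposition}\label{prop:main}
If $1<\beta<\bAT(h)$, $t>0$ and $t+b\le\beta$, then $\KL(\nu\|\gamma_v)>Bt^2$.
\end{proposition}

We prove this in the next subsection.

\begin{proof}[Proof of Item 1]
Suppose first that $t\le0$. Take $s=-t$ in \eqref{eq:Phi} and $\tau=t$ in \eqref{eq:prox}. This gives
\[
\Phi(\beta,\nu)\ge\KL(\nu^t\|\gamma_v)\ge0 .
\]
If $\Phi=0$, then $z=x+sm$ has law $\gamma_v$. Integration by parts gives $\nu[(z-h)m]=v\,\nu[p/(1+sp)]$, whereas \eqref{eq:stats} gives $\nu[(z-h)m]=v\,\nu[p]-sq$. Hence either $s=0$ or $\nu[p^2/(1+sp)]=B$. Under Plefka's condition this forces $s=0$. Then $\nu=\gamma_v$, so $q=q_\star$ and $\nu=\nu_\star$. Conversely, $\Phi(\beta,\nu_\star)=0$ by \eqref{eq:AT}.

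Now suppose that $t>0$. It suffices to show that $\KL(\nu\|\gamma_v)>Bt^2$. For $\beta>1$ this follows from \eqref{eq:spectral} and Proposition~\ref{prop:main}. For $\beta\le1$, \eqref{eq:spectral} gives $0<b\le1-t$, and therefore
\[
\nu[-tp-\log(1-tp)]<\frac{t^2\,\nu[p]}{2(1-t)}=\frac{Bb\,t^2}{2(1-t)}\le\frac{Bt^2}{2}.
\]
Thus $\Psi(\nu,-t)<0$, and \eqref{eq:prox} with $\tau=t$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Item 2]
For $\tau\ge0$ and $z>0$, let $M(z)$ be the positive solution of $\operatorname{artanh}M-\tau M=z$. Extend $M$ as an odd function. On $(0,\infty)$ it is increasing and strictly concave, so $zM'<M$ there. For $z\sim\gamma_v$ we have $\E[MM']\ge0$, since $h>0$. Consequently
\[
v\frac{d}{dv}\E M^2=\E[(z-h)MM']<\E M^2 .
\]
So $\E M^2/v$ decreases strictly from $\infty$ to $0$. The equation $\E M^2=Bv$ thus has a unique solution $v(\tau)$, which is continuous in $\tau$.

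Let $\nu_\tau$ be the law of $x=z+\tau M(z)$ for $z\sim\gamma_{v(\tau)}$. Then $m(x)=M(z)$ and $M'=p/(1-\tau p)>0$. The function $\tau\mapsto\nu_\tau[p^2]$ is continuous. It exceeds $B$ at $\tau=0$ and tends to zero as $\tau\to\infty$. Let $\tau_0>0$ be the last point where it equals $B$.

Any jump of $M$ at zero is upward. So at $\tau_0$, Cauchy--Schwarz and integration by parts give
\[
\beta q\ge\E[(z-h)M]\ge v\,\E M'>v\,\nu_{\tau_0}[p+\tau_0p^2]=q(b+\tau_0).
\]
Take $\nu=\nu_\tau$ with $\tau$ slightly larger than $\tau_0$. Then $\nu[p^2]<B$ and $b+\tau<\beta$. Writing $x-h+bm=(z-h)+(b+\tau)m$, we get $\nu[(x-h+bm)^2]<4v$. Finally, $\nu^\tau=\gamma_v$, so \eqref{eq:prox} gives
\[
\Phi(\beta,\nu)\le-\Psi(\nu,-\tau)\le\frac{\tau^2}{2}\big(B-\nu[p^2]\big)-\frac{\tau^3}{3}\nu[p^3].
\]
This is negative when $\tau$ is close enough to $\tau_0$.
\end{proof}

\subsection{Proof of the one-dimensional inequality: Proposition~\ref{prop:main}}

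\subsubsection{Gaussian preliminaries}

Let $\phi=\phi_v$ be the symmetrized density $(\gamma_v(x)+\gamma_v(-x))/2$. In this subsection, $\E=\E_v$ denotes integration against $\phi$, and $\int$ denotes integration against Lebesgue measure. All integrands are even, and monotonicity in $x$ always refers to $(0,\infty)$. Put
\[
U(x)=-v\,\phi'(x)/\phi(x)=x-h\tanh(hx/v).
\]
Then $\E[Uf]=v\,\E f'$ for odd $f$, and $1-h^2/v\le U'\le1$. Define the functions of $v$
\[
F=\E m^2,\qquad P=\E p=1-F,\qquad G=\E p^2 .
\]
The heat equation gives
\begin{equation}\label{eq:heat}
F'=\frac1v\E[Ump]=G-2\E[m^2p]=3G-2P,\qquad G'=-\frac2v\E[Ump^2]=8G-10\,\E p^3 .
\end{equation}
We will use the integrals
\[
\int p=2,\quad\int p^2=\tfrac43,\quad\int m^2p=\tfrac23,\quad\int m^2p^2=\tfrac4{15},\quad\int xmp=1,\quad\int xmp^2=\tfrac13 .
\]
The standard normal density is at most $0.4$, and its second derivative takes values in $[-0.4,0.18]$. Since $\partial_v\phi=\phi''/2$ and $\phi'(0)=0$, it follows that
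\begin{gather}
P\le0.8\,v^{-1/2},\qquad-0.18\le v^{3/2}F'\le0.4,\qquad v^{3/2}G'\le0.12,\label{eq:flat}\\
\phi(z)-\phi(x)\le v^{-3/2}\big\{0.2\,(x^2-z^2)_++0.09\,(z^2-x^2)_+\big\}.\label{eq:flat2}
\end{gather}

\begin{lemma}\label{lem:gauss}
\begin{enumerate}
\item[(a)] We have $(F/v)'<0$ and $(vG-F)'>0$, also when $h=0$. For $h>0$, the function $vG-F$ has a unique zero $v_c=v_c(h)$. Let $\bAT=G(v_c)^{-1/2}$. Then $\beta-\bAT$, $v_\star-v_c$ and $\beta^2G(v_\star)-1$ have the same sign.
\item[(b)] We have $h\le v_c$. If $v_c\le1.4$, then $h^2\le v_c/2$. If $v_c\le6$, then $h^2\le v_c$.
\item[(c)] Let $\beta<\bAT$. If $v_\star\le v\le6$, then $G\le B$. If $\max(v_\star,6)\le v\le\beta^2$, then
\[
v^{-3/2}\le0.61B,\qquad G\le B+\tfrac1{10}(Bv-F),\qquad G\le1.2B .
\]
\end{enumerate}
\end{lemma}

We will also use the \emph{single crossing} inequality. Suppose that $k\ge0$ on $(0,x_0)$ and $k\le0$ on $(x_0,\infty)$. Then $\int kr\le r(x_0)\int k$ if $r$ is nondecreasing, and the reverse inequality holds if $r$ is nonincreasing.

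\subsubsection{Necessary conditions for a counterexample}

Suppose, for a contradiction, that $\nu$ satisfies the hypotheses of Proposition~\ref{prop:main} and that $\KL(\nu\|\gamma_v)\le Bt^2$. From $0<t\le\beta-\beta^2(1-q)=\beta-\beta^2+v$ and $\beta\ge\max(1,\sqrt v)$ we get
\begin{equation}\label{eq:range}
t\le v,\qquad t\le\sqrt v\ \text{ if }v\ge1,\qquad q\ge1-\frac1{4t},\qquad v(1-q)^2<q .
\end{equation}
The Gibbs variational inequality states that $\log\gamma_v[e^f]\ge\nu[f]-\KL(\nu\|\gamma_v)$. Apply it with $e^f=e^{-\lambda p}\gamma_v(x-tm)/\gamma_v(x)$. Using \eqref{eq:stats}, we find that for every $\lambda\in\R$,
\begin{equation}\label{eq:gibbs}
\log\int\phi(x-tm)\,e^{-\lambda p}\ge\frac{Bt^2}{2}+(t-\lambda)(1-q).
\end{equation}
Note that $\int\phi(x-tm)(1-tp)=1$ for every $t$, by the fundamental theorem of calculus. Let $\omega(u)=2(e^{-u}-1+u)/u^2$. The choices $\lambda=t$, $\lambda=0$ and $\lambda=t-t^2/(2v)$ in \eqref{eq:gibbs} give, respectively,
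\begin{align}
Q:=\int\phi(x-tm)\,p^2\,\omega(tp)&>B,\label{eq:A}\\
\int\phi(x-tm)\,p&\ge1-q+\frac t2\big(B+(1-q)^2\big),\label{eq:B}\\
Z(t):=\int\phi(x-tm)\,e^{-tp-t^2m^2/(2v)}&\ge1 .\label{eq:C}
\end{align}
Finally, $\log\E e^{-\lambda p}\le-\lambda P+\lambda^2G/2$ for $\lambda\ge0$. The variational inequality with $f=-\lambda p$, optimized over $\lambda$, gives
\begin{equation}\label{eq:D}
Bv-F=P-\nu[p]\le t\sqrt{2GB}.
\end{equation}

We distinguish three cases. In each we show that $Q\le B$, which contradicts \eqref{eq:A}.

For $u>0$ we have $\omega(u)\le2/u$ and $\omega(u)\le3/(3+u)$. The second bound holds because $6-4u+u^2-(6+2u)e^{-u}$ is convex and has a double zero at the origin. Put $w=t/(3+t)$, so that $\omega(tp)\le1-wp$. By \eqref{eq:heat} and \eqref{eq:flat},
\begin{equation}\label{eq:gain}
\E[p^2\omega(tp)]\le G-w\,\E p^3\le(1-0.8w)G+0.012\,w\,v^{-3/2}.
\end{equation}

\subsubsection{Case 1: $t\ge2$}

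By \eqref{eq:range}, $t\le\sqrt v$ and $q\ge7/8$. We claim that $G\le1.2B$. For $v\ge v_\star$ this is Lemma~\ref{lem:gauss}(c). For $v<v_\star$, note that $\sqrt v\,\phi_v$ increases with $v$, so $G(v)\le G(v_\star)\sqrt{v_\star/v}\le B/\sqrt q$.

Apply \eqref{eq:flat2} with $z=x-tm$. We have $x^2-z^2\le\sinh^2x=m^2/p$ and $z^2-x^2\le t(t-2)m^2$. Bound $\omega(tp)$ by $1$ in the first resulting term and by $2/(tp)$ in the second. Together with \eqref{eq:gain} and $0.4\le w\le1$, this gives
\[
Q\le0.68G+v^{-3/2}\{0.012+0.134+0.12(t-2)\}\le0.816B+0.12\,t\,v^{-3/2}.
\]
The last term is at most $0.12/v=0.12B/q\le0.14B$. Hence $Q<B$.

\subsubsection{Case 2: $t<2$, and either $v\ge1.4$ or $t\ge1$}

Here $v\ge1$ and $|x-tm|\le|x|$. So \eqref{eq:flat2} reads
\begin{equation}\label{eq:flat3}
\phi(x-tm)-\phi(x)\le0.2\,v^{-3/2}(2txm-t^2m^2).
\end{equation}
Insert this in \eqref{eq:B}, and use $q/v+(1-q)^2\ge1/v-1/(4v^2)$. We obtain
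\[
Bv-F\ge\frac{t}{2v}\Big\{1-\frac1{4v}-\frac{0.8\,(1-t/3)}{\sqrt v}\Big\}>0 .
\]
Indeed, the bracket exceeds $0.14$ if $v\ge1.4$, and exceeds $0.21$ if $t\ge1$. By Lemma~\ref{lem:gauss}(a), $v>v_\star$.

Next, $0.2(\frac23t-\frac4{15}t^2)\le0.4w$. So \eqref{eq:gain} and \eqref{eq:flat3} give
\begin{equation}\label{eq:Qbound}
Q\le(1-0.8w)G+0.412\,w\,v^{-3/2}.
\end{equation}

Suppose that $v\le6$. Then $G\le B=q/v$, so $Q\le B$ as soon as $q\sqrt v\ge0.515$. This last inequality follows from \eqref{eq:range}, which gives $q>0.439$ if $v\ge1.4$, and $q\ge3/4$ if $t\ge1$.

Suppose that $v>6$. Lemma~\ref{lem:gauss}(c) and \eqref{eq:D} give $\sqrt{G/B}-\sqrt{B/G}\le t/7$. Therefore
\[
\frac GB\le\min(e^{t/7},1.2)\le\frac{3+0.74t}{3+0.2t}=\frac{1-0.26w}{1-0.8w}.
\]
For the second inequality, note that its right side is increasing and concave in $t$, equals $1$ at $t=0$, and exceeds $1.245>e^{1.5/7}$ at $t=1.5$. Since $0.412\,v^{-3/2}\le0.26B$, \eqref{eq:Qbound} again gives $Q\le B$.

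\subsubsection{Case 3: $t<1$ and $v<1.4$}

\emph{Step 1: we show that $v>v_c$ and}
\begin{equation}\label{eq:step1}
d:=\frac{vG-F}{\E[m^2p]}\ge\frac34t .
\end{equation}
This step uses only \eqref{eq:C} and the bounds on $t$ and $v$. Assume first that $v\ge v_c$. By Lemma~\ref{lem:gauss}(b), $h\le v$ and $h^2\le v/2$. In particular $U'\ge1/2$.

For $s\in[0,t]$, put $z=x-sm$ and $\rho_s=\phi(z)e^{-sp-s^2m^2/(2v)}$. Then $Z(s)=\int\rho_s$ and $Z(0)=1$. We compute
\begin{equation}\label{eq:rho}
\partial_s\log\rho_s=\frac{U(z)m}{v}-p-\frac{sm^2}{v},\qquad
\partial_x\log\rho_s=-\frac{(1-sp)U(z)}{v}+\Big(2s-\frac{s^2}{v}\Big)mp .
\end{equation}
Add $0=\int\partial_x(m\rho_s)$ to $Z'(s)$, and then use $U(z)m\le U(x)m-sm^2/2$. This gives
\[
Z'(s)=\frac sv\int\rho_s\big\{U(z)mp+(2v-s)m^2p-m^2\big\}
\le\frac sv\int\rho_sk+\frac sv\Big(d-\frac32s\Big)A(s),
\]
where $k=U(x)mp+(2v-d)m^2p-m^2$ and $A(s)=\int\rho_sm^2p$.

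By \eqref{eq:heat} and the definition of $d$, we have $\int\phi k=0$. Moreover,
\[
\frac{k}{m^2p}=\Big(\frac xm-\frac1p\Big)-h\,\frac{\tanh(hx/v)}{\tanh x}+2v-d
\]
is decreasing in $x$. Indeed, the first term equals $-\sum_{j\ge1}\frac{2j}{2j+1}m^{2j}$, and the ratio in the second is nondecreasing because $h/v\le1$. By \eqref{eq:rho}, $\rho_s/\phi$ is nondecreasing in $x$, since $0\le U(z)\le U(x)$ for $x>0$ and $s\le v$. Single crossing now gives $\int\rho_sk\le0$.

Also by \eqref{eq:rho}, $\partial_s\log\rho_s\ge-p-m^2=-1$. As $t<1$, the function $sA(s)$ is nondecreasing on $[0,t]$. Chebyshev's integral inequality and \eqref{eq:C} yield
\[
0\le Z(t)-1\le\frac1v\Big(d-\frac34t\Big)\int_0^tsA(s)\,ds .
\]
This proves \eqref{eq:step1}, and it rules out $v=v_c$.

It remains to rule out $v<v_c$. At $h=0$ we have $vG-F>0$, by Lemma~\ref{lem:gauss}(a). So if $v<v_c(h)$, there is $h'\in(0,h)$ with $v_c(h')=v$. The change of variables $z=x-tm$ gives
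\[
Z(t)-1=\int\phi(z)\Big\{\frac{e^{-tp-t^2(1-p)/(2v)}}{1-tp}-1\Big\}dz .
\]
The logarithm of the fraction is convex in $p$, negative at $p=0$ and positive at $p=1$. So the bracket changes sign once on $z>0$, from positive to negative. Replacing $h$ by $h'$ multiplies $\phi$ by a positive decreasing function. By single crossing, \eqref{eq:C} then holds for $h'$ too. But we have just shown that this is impossible when $v=v_c(h')$.

\medskip\noindent\emph{Step 2: we show that}
\begin{equation}\label{eq:step2}
G(v_c)\ge G(v)+\frac tv\,\E[Ump^2].
\end{equation}
Let $u\in[v_c,v]$. Then $h^2\le u/2$, so $\phi_u$ is decreasing and the corresponding $U$ satisfies $U\ge x/2$ for $x>0$. The function $m^2p\,(xp/m-1/2)$ has integral zero, and it changes sign once, from positive to negative. Single crossing gives $\E_u[Ump^2]\ge\frac12\E_u[xmp^2]\ge\frac14\E_u[m^2p]$. By \eqref{eq:heat},
\[
(uG-F)'=2\E_u[m^2p]-2\E_u[Ump^2]\le\tfrac32\E_u[m^2p].
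\]
Next, $\partial_x\partial_u\log\phi_u\ge x(1-2h^2/u)/u^2\ge0$ for $x>0$. So $\phi_u$ increases with $u$ in the likelihood ratio order. It follows that $\E_up^3/G$ is nonincreasing in $u$, and that $P/G$ is nondecreasing. Hence the nonnegative function
\[
r(u)=\frac{-G'(u)}{\E_u[m^2p]}=\frac{10\,\E_up^3/G-8}{P/G-1}
\]
is nonincreasing. Using \eqref{eq:step1}, we conclude that
\[
G(v_c)-G(v)=\int_{v_c}^vr(u)\,\E_u[m^2p]\,du\ge\tfrac23\,r(v)\,(vG-F)\ge-\frac t2G'(v).
\]
By \eqref{eq:heat}, this is \eqref{eq:step2}.

\medskip\noindent\emph{Step 3: we bound $Q$.}
Put $y=U(x)m\in[0,xm]$. Since $\phi$ is log-concave and $t\le v$,
\[
\frac{\phi(x-tm)}{\phi(x)}\le e^{ty/v}\le1+\frac tv(e^y-1).
\]
Also $\omega(tp)\le1-tp/4$, because $t<1$. Therefore
\begin{equation}\label{eq:step3}
Q\le G+\frac tv\E[Ump^2]+\frac tv\Big\{\E[p^2(e^y-1-y)]-\frac v4\E p^3\Big\}.
\end{equation}
We have $e^y-1-y\le\frac y2(e^y-1)$. Concavity of $\tanh$ gives $xm\le2\log\cosh x$, so $e^y-1\le m^2/p$. Thus
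\[
p^2(e^y-1-y)\le\tfrac12Um^3p\le\tfrac15U\big(m-\tfrac23m^3+\tfrac15m^5\big).
\]
The last inequality amounts to $30-95m^2+81m^4\ge0$, and this quadratic in $m^2$ has negative discriminant. The derivative of $m-\frac23m^3+\frac15m^5$ is $p^3$, so the right side has expectation $\frac v5\E p^3$. The bracket in \eqref{eq:step3} is therefore negative. By \eqref{eq:step2}, $Q\le G(v_c)=\bAT^{-2}<B$. This completes the proof of Proposition~\ref{prop:main}. \qed

\subsection{Proof of uniqueness: Theorem~\ref{thm:unique}}

Let $\beta_1<\bAT$ be the inverse temperature in the statement, and put $\beta_0=\min(\beta_1,1/10)$.

\subsubsection{The Hessian near $\nu_\star$}

The matrix $D^{1/2}LD^{1/2}$ has at most one positive eigenvalue. A $2\times2$ computation gives $\det(I-D^{1/2}LD^{1/2})=\Delta(\hat\nu)$, where
\[
\Delta(\nu)=q^{-2}\big\{(q-\nu[\ell mp])^2-\nu[m^2p]\,\nu[\ell^2p]\big\}.
\]
The integrands are bounded, so $\Delta$ is continuous on $\cG_1$. At $\nu_\star$ we have $t=0$, and integration by parts gives $\nu_\star[(x-h)mp]=vF'$ and $\nu_\star[(x-h)^2p]=bq-2v^2F'$. Hence
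\[
q^2\Delta(\nu_\star)=(q-vF')^2-2v\,\nu_\star[m^2p]\,(q-vF').
\]
By \eqref{eq:heat}, this means that
\begin{equation}\label{eq:Delta}
\Delta(\nu_\star)=\big(1-\beta^2F'(v_\star)\big)\big(1-\beta^2G(v_\star)\big).
\end{equation}
The first factor is always positive, by Lemma~\ref{lem:gauss}(a). The second is positive in the AT region.

\begin{lemma}\label{lem:hess}
There are $c,\eta_0>0$ such that the following holds for large $n$. If $(\beta,\hat\nu)\in\cG_1$ and $d_{\rm BL}(\hat\nu,\nu_\star)\le\eta_0$, then $\mathbb P(\lambda_{\min}(H)<c\mid T(\bx)=0)\le e^{-cn}$.
\end{lemma}

\begin{proof}
We work with \eqref{eq:condH}. By Gaussian concentration and compactness, it suffices to show that $\liminf\E\lambda_{\min}(H)>0$ along any sequence on which $\beta$ converges and $d_{\rm BL}(\hat\nu,\nu_\star)\to0$.

The Sudakov--Fernique inequality \cite[Theorem 2.2.3]{AT07} states that, of two Gaussian processes with the same mean, the one with larger increment variances has the larger expected supremum. Let $\boldsymbol g\sim\mathsf N(0,I_n)$. The increment variances of $u\mapsto2n^{-1/2}\|u\|\langle\boldsymbol g,u\rangle$ exceed those of $u\mapsto u^\sT Wu$ by
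\[
\tfrac2n(\|u\|^2-\|u'\|^2)^2+\tfrac4n(\|u\|\|u'\|-\langle u,u'\rangle)^2\ge0 .
\]
So for any $\delta\in(0,1/2)$,
\[
\E\lambda_{\min}(H)\ge\E\min_{\|u\|=1}\Big\{u^\sT H_0u-\frac{2\beta}{\sqrt n}\|\Pi u\|\langle\boldsymbol g,\Pi u\rangle\Big\}\ge\E\lambda_{\min}(H_1),
\]
where
\[
H_1=D^{-1}-\delta I-L-\frac{\beta^2}{n(b+\delta)}\Pi\boldsymbol g\boldsymbol g^\sT\Pi .
\]
The second inequality uses $2yz\le(b+\delta)y^2+z^2/(b+\delta)$ with $y=\|\Pi u\|$.

Let $R=(D^{-1}-\delta I)^{-1}$, so that $0\prec R\preceq2I$. Then $R^{1/2}H_1R^{1/2}=I-R^{1/2}LR^{1/2}-\tilde{\boldsymbol g}\tilde{\boldsymbol g}^\sT$ for a Gaussian vector $\tilde{\boldsymbol g}$ with covariance of norm $O(1/n)$. In probability,
\[
\|\tilde{\boldsymbol g}\|^2\to\frac{\beta^2\nu_\star[p/(1-\delta p)]}{b+\delta}=\frac{b+\delta\beta^2G(v_\star)+O(\delta^2)}{b+\delta}.
\]
By \eqref{eq:AT}, this limit is less than one for small $\delta$. Since $\Delta(\nu_\star)>0$ and $\|L\|\le C$, the top eigenvalue of $R^{1/2}LR^{1/2}$ is also at most $1-c$ for small $\delta$. This matrix has rank at most two, so the projection of $\tilde{\boldsymbol g}$ on its range tends to zero. Hence $H_1\succeq c'I$ for some $c'>0$, with probability tending to one. Finally, $H_1\succeq-C(1+\|\boldsymbol g\|^2/n)I$ always, and the claim about the expectation follows.
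\end{proof}

\subsubsection{Localization}

Decrease $\eta$ so that $\eta\le\eta_0$, and so that $d_{\rm BL}(\nu,\nu_\star)\le\eta$ implies $\beta^2\nu[p^2]\le1-c$ for all $\beta\in[\beta_0,\beta_1]$. The compact sets
\[
\cB_\varepsilon=\{(\beta,\nu)\in\cG_\varepsilon:\ \nu[p^2]\le B,\ d_{\rm BL}(\nu,\nu_\star)\ge\eta\}
\]
decrease to $\cB_0$ as $\varepsilon\downarrow0$. By Theorem~\ref{thm:rate} and lower semicontinuity, $\inf_{\cB_\varepsilon}\Phi>0$ for small $\varepsilon$. In the same way, $\lim_{\varepsilon\downarrow0}\inf_{\cG_\varepsilon}\Phi\ge0$. Theorem~\ref{thm:var} then gives the upper bound in \eqref{eq:zero}, and shows that $\E|\cZ_n(\beta;\cB_\varepsilon)|\le e^{-cn}$.

Now count the solutions in $\cG_\varepsilon$ with $d_{\rm BL}(\hat\nu,\nu_\star)\le\eta$ and $\lambda_{\min}(H)<c$. Apply Cauchy--Schwarz in \eqref{eq:KR}, followed by \eqref{eq:pointwise} and Lemma~\ref{lem:hess}. Their expected number is at most $\exp\{-cn/2-n\inf_{\cG_\varepsilon}\Phi+o(n)\}$, where $c$ does not depend on $\varepsilon$. This is exponentially small for small $\varepsilon$.

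Fix such an $\varepsilon$, and a grid from $\beta_0$ to $\beta_1$ with $O(n)$ points and spacing at most $1/n$. By a union bound, the following holds with probability at least $1-e^{-cn}$. We have $\|W\|\le2+\varepsilon$, and at every grid point every Plefka solution satisfies
\begin{equation}\label{eq:good}
d_{\rm BL}(\hat\nu,\nu_\star)\le\eta,\qquad\beta^2\hat\nu[p^2]\le1-c,\qquad H\succeq cI .
\end{equation}

\subsubsection{Continuation in $\beta$}

We work on this event and write $T_\beta$ for $T$. Put $K=H-D^{-1}$, so that $\|K\|\le C$ and $J=I+KD$. The map $(\bx,\beta)\mapsto J$ is $C$-Lipschitz from the Euclidean norm to the operator norm, and $\|\partial_\beta T_\beta\|\le C\sqrt n$.

Let $\bx$ be a Plefka solution at a grid point $\beta$, and let $\beta'$ be an adjacent grid point. At $(\bx,\beta)$, the matrix $J^{-1}=I-KH^{-1}$ has norm at most $C$ by \eqref{eq:good}. So the map $\bx'\mapsto\bx'-J^{-1}T_{\beta'}(\bx')$ is $\frac12$-Lipschitz on a ball of constant radius around $\bx$. It moves $\bx$ by at most $C/\sqrt n$. Hence $T_{\beta'}$ has exactly one zero in that ball, at distance $O(n^{-1/2})$ from $\bx$. By the margin in \eqref{eq:good}, this zero is again a Plefka solution.

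The same argument with $\beta'=\beta$ shows that distinct Plefka solutions at $\beta$ are separated by a constant distance. We thus have injections, in both directions, between the sets of Plefka solutions at adjacent grid points. Their number is therefore constant along the grid.

At $\beta_0$ we have $\|KD\|\le3\beta_0+3\beta_0^2<1$ everywhere, so $\bx\mapsto\bx-T_{\beta_0}(\bx)$ is a contraction of $\R^n$. There is exactly one solution at $\beta_0$, and it satisfies \eqref{eq:Plefka}. Hence there is exactly one Plefka solution at $\beta_1$. Its existence also gives the lower bound in \eqref{eq:zero}. \qed

\subsection{Proof of proliferation: Theorem~\ref{thm:many}}

Take $\nu$ from Item 2 of Theorem~\ref{thm:rate}. The function $\theta\mapsto\Delta((1-\theta)\nu+\theta\nu_\star)$ is rational, and it does not vanish at $\theta=1$ by \eqref{eq:Delta}. The three strict inequalities of Item 2 persist for small $\theta$; for the last one, use convexity of $\KL$. We may therefore assume that $\Delta(\nu)\neq0$.

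By \eqref{eq:border} and Lemma~\ref{lem:det}(a), $\E[\det H\mid T(\bx)=0]=\E\det(H_0+i\xi\Pi)$. Shift the contour of the $\xi$-integral by $ib$, and use $nBb=\sum_jp_j$, where $p_j=p(x_j)$. This gives
\[
\E[\det J\mid T(\bx)=0]=e^{nBb^2/2}\,\E\Big[\Delta_n(\xi)\prod_{j=1}^n(1+i\xi p_j)e^{-i\xi p_j}\Big],
\]
where $\Delta_n(\xi)=\det\big(I-(D^{-1}+i\xi I)^{-1}(L+i\xi ee^\sT)\big)$. The matrix subtracted from $I$ has rank at most two and bounded norm, so $\Delta_n$ is uniformly bounded.

Write $\xi=\beta g/\sqrt n$, and let $\hat\nu\to\nu$ within $\cG_1$. Then $\Delta_n(\xi)\to\Delta(\nu)$. The product converges to $\exp(\beta^2\nu[p^2]g^2/2)$, and its modulus is at most $\exp(\beta^2\hat\nu[p^2]g^2/2)$. Since $\beta^2\nu[p^2]<1$, dominated convergence gives
\begin{equation}\label{eq:lower}
e^{-nBb^2/2}\,\E[\det J\mid T(\bx)=0]\to\frac{\Delta(\nu)}{\sqrt{1-\beta^2\nu[p^2]}}\neq0 .
\end{equation}

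By the law of large numbers, there are sets $\mathcal A_n\subset\R^n$ with $\nu^{\otimes n}(\mathcal A_n)\to1$ on which, uniformly,
\[
\hat\nu\to\nu,\qquad\hat\nu[x^2]\to\nu[x^2],\qquad\frac1n\sum_{i=1}^n\log\frac{d\nu}{d\gamma_{v(\nu)}}(x_i)\to\KL(\nu\|\gamma_{v(\nu)}).
\]
For large $n$, every $\bx\in\mathcal A_n$ has $(\beta,\hat\nu)\in\cB$. Restrict \eqref{eq:KR} to $\mathcal A_n$, and use $\E|\det J|\ge|\E\det J|$. Then \eqref{eq:density} and \eqref{eq:lower} give
\[
\E|\cZ_n(\beta;\cB)|\ge\exp\big\{nBt^2-n\,\KL(\nu\|\gamma_v)-o(n)\big\}=e^{-n\Phi(\beta,\nu)-o(n)} .
\]
Since $\Phi(\beta,\nu)<0$, the theorem follows. \qed

\appendix
\section{Deferred proofs}

\subsection{Proof of Lemma~\ref{lem:det}}

We use two known duality formulas for characteristic polynomials (see \cite{Des09}), and include a short derivation. If $f$ is a symmetric polynomial of the eigenvalues, then $\E f(A-\beta W')=e^{(\beta^2/n)\mathcal L}f(a_1,\dots,a_N)$. Here
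\[
\mathcal L=\sum_j\partial_j^2+\sum_{j<k}\frac{\partial_j-\partial_k}{a_j-a_k}
\]
is the generator of Dyson's Brownian motion, and the exponential series is finite.

For $f=\prod_j(a_j+\zeta)$ we have $\mathcal Lf=-\frac12\partial_\zeta^2f$. This gives (a).

For (b), let $y\in\R^5$, $f_j=(a_j+\zeta)^2+\|y\|^2$ and $f=\prod_jf_j$. Direct differentiation gives
\[
\mathcal Lf=f\Big\{\sum_j\frac2{f_j}+\sum_{j\ne k}\frac{\|y\|^2-(a_j+\zeta)(a_k+\zeta)}{f_jf_k}\Big\}=\frac14\Big(\sum_{l=1}^5\partial_{y_l}^2-\partial_\zeta^2\Big)f .
\]
Hence, for independent $y_0,\dots,y_5\sim\mathsf N(0,\beta^2/(2n))$ and $y=(y_1,\dots,y_5)$,
\[
\E\det(A-\beta W')^2=\E\prod_j\big\{(a_j+iy_0)^2+\|y\|^2\big\}.
\]
Shift the contour of $y_0$ by $i\chi$. This multiplies the modulus of the Gaussian density by $e^{nB\chi^2}$. The $j$th factor now has modulus at most $(a_j-\chi)^2+S$, where $S=y_0^2+\|y\|^2$. By the AM--GM inequality and the hypothesis on $\chi$,
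\[
\E\det(A-\beta W')^2\le e^{nB\chi^2}\det(A-\chi I)^2\,\E(1+BS)^n .
\]
Since $nBS$ is a Gamma variable of shape $3$,
\[
\E(1+BS)^n=\sum_{j=0}^n\binom nj\frac{(j+2)!}{2n^j}\le Cn^3 .
\]
This proves (b). \qed

\subsection{Proof of Lemma~\ref{lem:gauss}}

\emph{(a)} For $x>0$ we have $Up\le xp<m$. By \eqref{eq:heat},
\[
(F/v)'=-v^{-2}\,\E[m(m-Up)]<0,\qquad(vG-F)'=2\,\E[mp(m-Up)]>0 .
\]
The first inequality is the Lata\l a--Guerra lemma \cite{Tal11}. It shows that the equation $F(v)=Bv$ has a unique solution $v_\star$, which increases with $\beta$. The function $vG-F$ goes from $-\tanh^2h$ to $+\infty$. The remaining claims follow from $\beta^2G(v_\star)=v_\star G(v_\star)/F(v_\star)$.

\medskip\noindent\emph{(b)} Let $v=v_c$, $\theta=h^2/v$ and $r=G/P\le1$. The quantities $P$ and $G$ decrease with $h\ge0$, since $p$ is even and unimodal. As $\partial_h\gamma_v[m]=P$, we get $\gamma_v[m]\ge hP$. Bessel's inequality for the Hermite polynomials of degrees $0$, $1$ and $3$ gives
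\[
F\ge h^2P^2+vP^2+\frac{v^3}{6}(\E m''')^2,\qquad\text{where }\E m'''=-2F'=-2P(3r-2).
\]
At $v_c$ we have $F=vG$, and so $1/P=1+vr$. Dividing by $vP^2$ yields
\begin{equation}\label{eq:theta}
\theta\le r+vr^2-1-\tfrac23v^2(3r-2)^2 .
\end{equation}
In particular $\theta\le v$, which means $h\le v_c$.

Let $v\le1.4$. If $r\le2/3$, then \eqref{eq:theta} gives $\theta\le0.29$. Otherwise put $y=v(3r-2)\in(0,v]$. The right side of \eqref{eq:theta} equals
\[
-\frac13+\frac{4(v+y)}{9}+\frac{3y+y^2}{9v}-\frac23y^2 ,
\]
which is convex in $v\in[y,1.4]$. At $v=y$ it equals $y-\frac23y^2\le\frac38$. At $v=1.4$ it is at most $0.29+0.69y-0.58y^2<\frac12$. So $\theta\le1/2$.

Let $1.4\le v\le6$, and suppose that $h^2>v$. When $h^2=v$, the density $\phi$ is maximal at the origin, where it is at most $0.242/\sqrt v$. By monotonicity in $h$,
\[
1=vG+P\le0.242\,\big(\tfrac43\sqrt v+2/\sqrt v\big).
\]
The right side is convex in $\sqrt v$, and it is less than $0.99$ at both endpoints. This is a contradiction.

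\medskip\noindent\emph{(c)} For $v\ge v_\star$ we have $F\le Bv$. So if $v_\star\le v\le v_c$, then $G\le F/v\le B$. If $v_c<v\le6$, then (b) shows that $U\ge0$ on $(0,\infty)$ for every variance in $[v_c,v]$. Thus $G'\le0$ on this interval, and $G(v)\le G(v_c)<B$.

Let $v\ge v_0:=\max(v_\star,6)$. By \eqref{eq:flat}, $Bv^{3/2}\ge\sqrt v\,F\ge\sqrt6-0.8$, so $v^{-3/2}\le0.61B$. Using \eqref{eq:flat} again,
\[
G'\le0.0732B,\qquad(Bv-F)'\ge0.756B .
\]
At $v_0$ we have $G\le B$ and $Bv-F\ge0$. Integrating from $v_0$ gives $G\le B+\frac1{10}(Bv-F)$. Finally, if $v\le\beta^2$, then
\[
Bv-F\le P=\tfrac32G-\tfrac12F'\le\tfrac32G+0.06B .
\]
Combining the last two bounds gives $G\le1.2B$. \qed

\end{document}
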